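\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate, mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{thmjet}{Theorem 4.3}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

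\begin{document}

\title[Effective Bott Vanishing]{Effective Bott Vanishing on Smooth Projective Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sheaves of differential forms on a smooth projective variety lose their higher cohomology once they are twisted by a large multiple of a very ample divisor. We prove that a multiple of order $\sqrt{g}$ is enough, where $g$ is the sectional genus, with a constant that is polynomial in the dimension. The same multiple works after a further twist by any nef line bundle. Earlier bounds were linear in the degree. Examples show that the order $\sqrt g$ is optimal, and that the statement fails for divisors which are only ample and base point free.
\end{abstract}

\maketitle

\section{Introduction}

A smooth curve of genus $g$ in projective space has degree greater than $\sqrt{2g}$, as one sees by projecting it to the plane. Consequently, $k$ times its hyperplane class is nonspecial for all $k\geq\sqrt{2g}$. Now let $H$ be a very ample divisor on a smooth projective variety $X$ of any dimension $n$. By Serre's theorem,
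\[
H^i(X,\Omega^p_X(kH))=0\qquad\text{for all $i>0$ and all $p$}
\]
when $k$ is large. On $\P^n$ this holds for every $k\geq1$ (\cite{Bott}), and the property is named after Bott. It is the hypothesis under which the Hodge filtration of a hypersurface in $|kH|$ is described by rational forms on $X$. Fujita (\cite{Fuj}) showed that a single threshold for $k$ serves for all nef twists at once. How large does this threshold have to be?

The known answers are linear in the degree $d=H^n$. Mumford (\cite{BM}) observed that $(d-n-2)H-K_X$ is base point free, which handles $p=0$ by Kodaira vanishing. Noma (\cite{Noma}) and Kwak and Park (\cite{KP}) refined this to show that $\sO_X$ is $(d-e)$-regular when $X$ is nondegenerate of codimension $e$. For $p>0$, Scheiblechner (\cite{Sch}) deduced a bound linear in $d$ from the vanishing theorem of Bertram, Ein and Lazarsfeld (\cite{BEL}). The case of curves suggests instead a bound of order $\sqrt g$, where $g$ is the sectional genus. This is never larger than $d$, and is usually much smaller. Such a bound cannot come from making $kH-K_X$ positive, since that divisor may fail to be nef until $k$ is about $2g$ (Example \ref{E:roth}).

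We therefore apply vanishing theorems on a descending chain of auxiliary varieties mapping to the ambient projective space. On each of them the cohomology is controlled by a subscheme of codimension two, which comes from a generic projection of $X$ onto a hypersurface. This subscheme has degree of order $g$, relative to the degree of the auxiliary variety. It thus lies on a $\Q$-divisor of degree of order $\sqrt g$, whose components are the next varieties in the chain. The argument applies most naturally to the bundle $\sJ$ of one-jets of sections of $H$.

\begin{thmjet}
For all $n\geq 1$ and $q\geq0$ there is a constant $C(n,q)$ such that $H^i(X,\sJ^{\otimes q}(kH+P))=0$ for all $i>0$, all nef divisors $P$, and all $k\geq C(n,q)\sqrt{g+1}$.
\end{thmjet}

Resolving the sheaves of forms by exterior powers of $\sJ$ gives the analogue, in every dimension, of the statement about curves.

\begin{mthm}
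Let $X$ be a smooth complex projective variety of dimension $n$, and let $H$ be a very ample divisor of sectional genus $g$. If
\[
k\geq 40\,(n+2)^6\sqrt{g+1},
\]
then $H^i(X,\Omega^p_X(kH+P))=0$ for all $i>0$, all $p\geq 0$ and every nef divisor $P$.
\end{mthm}

The order of growth in $g$ is optimal for every $n$ and every $p<n$ (Example \ref{E:hyp}). For $p=n$, Kodaira vanishing applies to all $k\geq1$. We do not determine the best constant. It must grow at least linearly in $n$, and when $g$ is comparable to $d^2$ the earlier bounds can be numerically better than ours.

The proof borrows two ideas. Induction on the dimension of a support is modeled on the proof of Fujita's theorem. Constructing a singular divisor in general position and then specializing it is a device of Angehrn and Siu (\cite{AS}).

\section{Definitions and Conventions}

We work over $\C$, and varieties are irreducible. We pass freely between line bundles and divisors, and write $H^i$ for the hypercohomology of a complex. A coherent sheaf $\sG$ on projective space is \emph{$0$-regular} if $H^i(\sG(-i))=0$ for all $i>0$. Such a sheaf has a possibly infinite resolution whose $j$-th term is a direct sum of copies of $\sO(-j)$ (\cite[Prop.~1.8.8]{Laz}).

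From now on $X$ is a smooth projective variety of dimension $n\geq1$ and $H$ is very ample. Its degree $d$ and \emph{sectional genus} $g$ are defined by
\[
d=H^n,\qquad 2g-2=(K_X+(n-1)H)\cdot H^{n-1}.
\]
After a generic projection, or a linear inclusion, we may assume that
\[
X\subset\P^r,\qquad r=2n+1,
\]
so that $X$ has codimension $e=n+1$. We view $\P^r$ as the space of lines in $U=\C^{r+1}$, and sheaves on $X$ as sheaves on $\P^r$. The pullback of the hyperplane class to any scheme over $\P^r$ is again denoted by $H$ or $\sO(1)$.

Put $\sN=N_{X/\P^r}(-1)$. The jet bundle $\sJ$ sits in exact sequences
\begin{equation}\label{eq:jet}
0\to\sN^\vee\to U^\vee\otimes\sO_X\to\sJ\to0,\qquad
0\to\Omega^1_X\to\sJ(-1)\to\sO_X\to0 .
\end{equation}
Thus $\sN$ and $\sJ$ are globally generated. Both have determinant
\[
R=K_X+(n+1)H,\qquad\text{and}\qquad R\cdot H^{n-1}=2g-2+2d .
\]
The Koszul complex of the second sequence gives, for $0\leq p\leq n$, a resolution
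\begin{equation}\label{eq:koszul}
0\to(\textstyle\bigwedge^{n+1}\sJ)(-n-1)\to\cdots\to(\bigwedge^{p+1}\sJ)(-p-1)\to\Omega^p_X\to0 .
\end{equation}

\subsection{Positive Line Bundles}

\begin{defn}
Let $Z$ be a smooth projective variety of dimension at most $r$, with a morphism $f:Z\to\P^r$, and let $t\geq0$. A line bundle $M$ on $Z$ is \emph{$t$-positive} if
\[
M-K_Z-\Delta-tH\quad\text{is ample}
\]
for some $\Q$-divisor $\Delta$ with simple normal crossing support and coefficients in $[0,1)$.
\end{defn}

The morphism $f$ need not be generically finite. If $M$ is $t$-positive, $P$ is nef and $0\leq j\leq t$, then $M(P-jH)$ is $(t-j)$-positive. By Kawamata--Viehweg vanishing (\cite[Thm.~9.1.18]{Laz}), a $t$-positive line bundle has no higher cohomology. We need three standard complements, the first of which is a form of the Griffiths vanishing theorem (cf.\ \cite[\S7.3]{Laz}).

\begin{lemma}\label{L:pos}
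Let $M$ be a $t$-positive line bundle on $Z$.
\begin{enumerate}[\upshape (i)]
\item If $\sE$ is a globally generated vector bundle on $Z$ and $s\geq0$, then $M\otimes(\sE\otimes\det\sE)^{\otimes s}$ has no higher cohomology.
\item If $t\geq r$ and $\sG$ is a $0$-regular sheaf on $\P^r$, then $H^i(Z,M\otimes Lf^*\sG)=0$ for $i>0$.
\item Let $\pi:Z'\to Z$ be a projective log resolution of $(Z,\Delta)$. Then there is a $t$-positive line bundle $M'$ on $Z'$ with $R\pi_*M'=M$. Its divisor $\Delta'$ is supported on the union of $\pi^{-1}(\Delta)$ and the exceptional divisors.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\pi:Y\to Z$ be the fiber product of $s$ copies of the bundle of rank one quotients of $\sE$, with tautological classes $\xi_1,\ldots,\xi_s$. Our vector bundle is $R\pi_*M_Y$, where $M_Y=\pi^*(M+s\det\sE)+\sum\xi_a$. The class
\[
M_Y-K_Y-\pi^*\Delta=\pi^*(M-K_Z-\Delta)+(\rank\sE+1)\textstyle\sum\xi_a
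\]
is ample, since $\sum \xi_a$ is nef and relatively ample. So Kawamata--Viehweg vanishing applies on $Y$.

(ii) By the linear resolution of $\sG$, it is enough that $H^{i+j}(Z,M(-j))=0$ for all $j\geq0$. For $j\leq r$ this is Kawamata--Viehweg vanishing, and for $j>r$ it holds because $\dim Z\leq r$.

(iii) Write $K_{Z'}+\Gamma=\pi^*(K_Z+\Delta)$, and put $M'=\pi^*M-\lfloor\Gamma\rfloor$. As $(Z,\Delta)$ is klt, the divisor $-\lfloor\Gamma\rfloor$ is effective and exceptional. Together with relative vanishing this gives $R\pi_*M'=M$. The class $M'-K_{Z'}-\{\Gamma\}-tH$ is the pullback of an ample class. It becomes ample when we add to $\{\Gamma\}$ a small multiple of an effective exceptional divisor whose negative is relatively ample.
\end{proof}

\section{Constructing Divisors of Small Degree}

The square root in the Main Theorem comes from a dimension count, which we first carry out for a subvariety of codimension two in general position. In the next two lemmas:
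\begin{itemize}
\item $Z$ is a smooth projective variety of dimension $w\geq2$, and $f:Z\to\P^r$ is generically finite onto its image;
\item $Y\subset\P^r$ is a nonempty reduced subscheme of pure codimension two;
\item $b$ is an integer with $b\geq r\sqrt{\deg Y}$.
\end{itemize}
For $\gamma\in\GL(U)$ we put $\Theta_\gamma=(\gamma\circ f)^{-1}(Y)$.

\begin{lemma}\label{L:count}
For general $\gamma$, the scheme $\Theta_\gamma$ is generically reduced of pure codimension two. Moreover, for $\mu\gg0$ some nonzero section of $\sO_Z(\mu b)$ vanishes to order at least $\mu$ along every component of $\Theta_\gamma$.
\end{lemma}

\begin{proof}
Let $\eta:\widetilde Y\to Y$ be a resolution, and set
\[
\mathcal T=\{(z,y,\gamma)\in Z\times\widetilde Y\times\GL(U)\mid\gamma f(z)=\eta(y)\}.
\]
This is a fiber bundle over $Z\times\widetilde Y$, so it is smooth over $Z$. Take $\gamma$ general. By Kleiman's theorem (\cite{Kl}), $\Theta_\gamma$ is generically reduced of pure codimension two, the map $\mathcal T\to\GL(U)$ is smooth along the fiber $\widetilde\Theta$ over $\gamma$, and $\widetilde\Theta$ maps birationally onto $\Theta_\gamma$. Also $\widetilde\Theta\cdot H^{w-2}=\deg Y\cdot H^w$.

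Fix a general point on each component of $\widetilde\Theta$. Since $\mathcal T\to Z$ is smooth, the tangent space of $\GL(U)$ at $\gamma$ surjects onto the normal space of $\Theta_\gamma$ at each of these points. Let $\mathcal T'$ be the preimage in $\mathcal T$ of a general smooth surface through $\gamma$. Then $\mathcal T'\to Z$ is \'etale at the chosen points, and $\widetilde\Theta$ has trivial normal bundle of rank two in $\mathcal T'$.

Orders of vanishing along $\Theta_\gamma$ may therefore be computed on $\mathcal T'$. A section of $\sO_Z(\mu b)$ which vanishes to order $j$ along every component has a leading term in $H^0(\widetilde\Theta,\sO(\mu b))^{\oplus(j+1)}$, and it vanishes to order $j+1$ if this term is zero. As $H$ is nef, vanishing to order $\mu$ imposes at most
\[
\binom{\mu+1}{2}h^0(\widetilde\Theta,\sO(\mu b))=\frac{b^{w-2}\deg Y\cdot H^w}{2\,(w-2)!}\,\mu^w+o(\mu^w)
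\]
conditions. On the other hand $h^0(Z,\sO(\mu b))=b^wH^w\mu^w/w!+o(\mu^w)$. The second number is eventually the larger, because $H^w>0$ and $b^2>\binom w2\deg Y$.
\end{proof}

Next we let $\gamma$ tend to the identity. Take $v\in\End(U)$ general with respect to $f$ and $Y$, and put $\gamma_\lambda=1+\lambda v$. Then Lemma \ref{L:count} applies to $\gamma_\lambda$ for all but finitely many $\lambda\in\C$. Define $\Phi(z,\lambda)=\gamma_\lambda f(z)$.

\begin{lemma}\label{L:limit}
Let $T\subset Z$ be a local complete intersection of codimension two. Suppose that every component of $T$ has a point $z$ with the following property. In the analytic local ring of $Z\times\C$ at $(z,0)$ there is an ideal $J$, generated by two elements, which contains the pullback of $\sI_Y$ under $\Phi$ and restricts to $\sI_T$ on $\lambda=0$. Then $H^0(Z,\sI_T^\mu(\mu b))\neq0$ for some $\mu>0$.
\end{lemma}

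\begin{proof}
Over a dense Zariski open subset of the $\lambda$-line, the schemes $(\Theta_{\gamma_\lambda})_{\mathrm{red}}$ form a flat family. Fix $\mu$. The sections of $\sO_Z(\mu b)$ vanishing to order $\mu$ along $\Theta_{\gamma_\lambda}$ are those whose $(\mu-1)$-jet restricts to zero on this reduced scheme. After we shrink the open set, they form the kernel at $\lambda$ of a map of vector bundles. Either this map is injective at all but finitely many points, or it has a nonzero kernel over $\C(\lambda)$.

Since $\C$ is uncountable, Lemma \ref{L:count} shows that the second alternative holds for some $\mu$. Clearing denominators and dividing by a power of $\lambda$, we obtain
\[
\sigma\in H^0(Z,\sO(\mu b))[\lambda],\qquad\sigma(0)\neq0,
\]
such that $\sigma(\lambda)$ vanishes to order $\mu$ along $\Theta_{\gamma_\lambda}$ for all but finitely many $\lambda$.

Let $z$ and $J$ be as in the statement. The two generators of $J$, together with $\lambda$, form a regular sequence. So $V(J)$ is flat over the $\lambda$-line, and its general fiber is a subscheme of $\Theta_{\gamma_\lambda}$ of the same dimension. As $\Theta_{\gamma_\lambda}$ is generically reduced, near a general point of any component of $V(J)$ the space $V(J)$ is smooth over the line and its fibers agree with the $\Theta_{\gamma_\lambda}$. Hence $\sigma\in J^\mu$ at such points.

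Powers of a complete intersection ideal in a regular ring have no embedded primes. Therefore $\sigma\in J^\mu$, and $\sigma(0)\in\sI_T^\mu$ at $z$. The same fact, applied to $\sI_T$, shows that $\sigma(0)$ lies in $\sI_T^\mu$ everywhere.
\end{proof}

\subsection{Divisors from Generic Projections}

We now take for $Y$ a cone over a divisor of $X$. The outcome depends on whether or not the image of $Z$ lies in $X$.

\begin{prop}\label{P:div}
Let $A$ be a base point free divisor on $X$, and let $b$ be a positive integer with $b\geq r\sqrt{A\cdot H^{n-1}}$. Let $W\subset\P^r$ be a subvariety. Then there exist a smooth divisor $V\in|A|$, a resolution $f:Z_0\to W$, an effective divisor $T$ on $Z_0$, and a $\Q$-divisor $G\geq T$ with the following properties.
\begin{enumerate}[\upshape (i)]
\item Either $G=0$ or $G\sim_\Q bH$.
\item If $W\not\subset X$, then $\sI_V\cdot\sO_{Z_0}=\sO_{Z_0}(-T)$, where $\sI_V$ is the ideal of $V$ in $\P^r$.
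\item If $W\subset X$, then $F=f^{-1}(V)$ is an effective divisor, possibly zero, and there is a map
\[
\alpha:\sO_F^{\oplus(e-1)}\oplus\sO_F(-1)\to f^*\sN|_F
\]
such that the zero scheme of $\det\alpha$, as a subscheme of $Z_0$, is $T$.
\end{enumerate}
\end{prop}

\begin{proof}
We first find a resolution $f:Z\to W$ on which the subscheme described in (ii) or (iii) is either empty or a local complete intersection $T_0$ of codimension two. If it is empty, as it must be when $\dim W\leq1$, we take $Z_0=Z$ and $G=T=0$.

Otherwise we shall verify the hypothesis of Lemma \ref{L:limit}, and so obtain a nonzero section $\sigma$ of $\sI_{T_0}^\mu(\mu b)$. We then let $Z_0\to Z$ be a log resolution of $\sI_{T_0}$, let $T$ be the inverse image of $T_0$, and let $G$ be the pullback of $\frac1\mu\operatorname{div}(\sigma)$.

In both cases, $L\subset U$ will be a general subspace of dimension $e-1$, and $\pi:\P^r\dashrightarrow\P^{n+1}$ will be the projection from $\P(L)$. We take for $Y$ the closure of $\pi^{-1}(\pi(V))$. It has codimension two and degree at most $A\cdot H^{n-1}$.

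\smallskip
\emph{Case (1): $W\not\subset X$.} Choose $Z$ so that $f^{-1}(X)$ is a divisor, possibly zero. Choose $V$ general, so that it contains the image of no component of this divisor. Locally $\sI_V$ is generated by $\sI_X$ and one more element. Hence $T_0=f^{-1}(V)$ is empty or a local complete intersection of codimension two.

Fix a point $z$ on each component of $T_0$, and write $x=f(z)$. The conormal space of $V\subset\P^r$ at $x$ surjects onto the two-dimensional space $\sI_{T_0}/\mathfrak m_z\sI_{T_0}$. Now choose $L$ general. Then $L$ injects into the normal space of $V$ at $x$, which has dimension $e+1$, and its annihilator in the conormal space maps isomorphically onto $\sI_{T_0}/\mathfrak m_z\sI_{T_0}$.

So $\pi$ maps the germ $(V,x)$ isomorphically onto a smooth germ of codimension two in $\P^{n+1}$. Let $y_1,y_2$ be the pullbacks to $\P^r$ of its two equations. They define a branch of $Y$ at $x$. By Nakayama's lemma, $y_1\circ f$ and $y_2\circ f$ generate $\sI_{T_0}$ at $z$. The ideal $J=(y_1\circ\Phi,\,y_2\circ\Phi)$ is as required.

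\smallskip
\emph{Case (2): $W\subset X$.} Take any resolution $Z$, and any smooth $V\in|A|$ not containing $W$. Since $U$ generates $\sN$, for general $L$ the map $L\otimes\sO_F\to f^*\sN|_F$ is injective on fibers outside a subset of codimension at least two in $F$.

An element $v\in\End(U)$ gives a map $\sO_X(-1)\to U\otimes\sO_X\to\sN$, and these sections generate $\sN(1)$. Let $\alpha$ be the map defined by $L$ and a general $v$. Then $\det\alpha$ vanishes on no component of $F$. Its zero scheme $T_0$ is therefore empty or a local complete intersection of codimension two in $Z$. We use this same $v$ to define $\Phi$.

Let $z$ be a general point of a component of $T_0$, and write $x=f(z)$. Then $L$ injects into the fiber of $\sN$ at $x$, so $\pi$ maps the germ $(X,x)$ isomorphically onto a smooth hypersurface germ. The corresponding branch of $Y$ has equations $y_1,y_2$, pulled back from $\P^{n+1}$, where $y_2$ defines this hypersurface and $y_1|_X$ is a local equation of $V$.

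Since $y_2\circ f=0$, we can write $y_2\circ\Phi=\lambda\psi$. The restriction of $\psi$ to $\lambda=0$ is the pullback to $Z$ of the derivative of $y_2$ along the vector field $v$. Near $x$, the form $dy_2$ generates the annihilator of $L$ in the conormal bundle of $X$. So on $F$ this derivative is a unit multiple of $\det\alpha$. The ideal $J=(y_1\circ\Phi,\,\psi)$ is as required.
\end{proof}

Properties (i)--(iii) and the inequality $G\geq T$ persist when $T$, $G$, $F$ and $\alpha$ are pulled back along a surjective morphism $Z\to Z_0$ of smooth projective varieties. We keep the same letters for these pullbacks.

\section{Vanishing for Differential Forms}

\subsection{Tensor Powers of the Jet Bundle}

Fix $q\geq0$ and a nef divisor $P$ on $X$. Put $\sF=\sJ^{\otimes q}(P)$, and define
\begin{equation}\label{eq:const}
\begin{gathered}
m=e(q+e),\qquad A=mR,\qquad \nu=(q+1)(e+1)(q+e+1),\\
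b=\max\Bigl\{1,\bigl\lceil r\sqrt{m(2g-2+2d)}\,\bigr\rceil\Bigr\}.
\end{gathered}
\end{equation}
Proposition \ref{P:div} applies to this $A$ and $b$. We first show that the divisor $T$ controls the cohomology of $Lf^*\sF$, where the derived pullback is taken from $\P^r$.

\begin{lemma}\label{L:kill}
Let $Z_0\to W$ be as in Proposition \ref{P:div}. Let $Z$ be a smooth projective variety of dimension at most $r$ with a surjection $Z\to Z_0$, and write $f:Z\to\P^r$ for the composite. Let $M_0,\ldots,M_\nu$ be $r$-positive line bundles on $Z$ with $M_{c+1}=M_c(-D_c)$ for divisors $D_c\geq T$. Then the natural map
\[
H^i(Z,M_\nu\otimes Lf^*\sF)\to H^i(Z,M_0\otimes Lf^*\sF)
\]
is zero for every $i>0$.
\end{lemma}

\begin{proof}
Fix $i>0$. Say that a complex $\sG$ on $Z$ \emph{dies in $a$ steps} if the map $H^i(M_{c+a}\otimes\sG)\to H^i(M_c\otimes\sG)$ is zero whenever $0\leq c\leq\nu-a$. This property passes to direct sums and direct summands. If the outer terms of an exact triangle $\sG'\to\sG\to\sG''\xrightarrow{+1}$ die in $a'$ and $a''$ steps, then $\sG$ dies in $a'+a''$ steps. We must show that $Lf^*\sF$ dies in $\nu$ steps.

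\smallskip
\emph{Case (1): $W\not\subset X$.} For $1\leq j\leq n$ we have
\[
\sF(A-jH)=(\sJ\otimes\det\sJ)^{\otimes q}\bigl(K_X+(n+1-j)H+(m-q-1)R+P\bigr),
\]
and $m\geq q+1$. By Lemma \ref{L:pos}(i), applied on $X$, the sheaf $\sF(A)$ is $0$-regular. So $Lf^*(\sF(A))$ dies in zero steps by Lemma \ref{L:pos}(ii).

Consider the exact triangle
\[
\sC[-1]\to Lf^*\sF\to Lf^*(\sF(A))\xrightarrow{+1},\qquad\sC=Lf^*(\sF(A)|_V).
\]
As $V$ is smooth of codimension $e+1$ in $\P^r$, the complex $\sC$ has at most $e+2$ nonzero cohomology sheaves. Each is annihilated by $\sI_V\cdot\sO_Z=\sO_Z(-T)$, so every shift of it dies in one step. Hence $Lf^*\sF$ dies in $e+2\leq\nu$ steps.

\smallskip
\emph{Case (2): $W\subset X$.} Write $h:Z\to X$ for the induced morphism. The cohomology sheaf of $Lf^*\sF$ in degree $-j$ is
\[
h^*\bigl(\sF\otimes\textstyle\bigwedge^j\sN^\vee\bigr)(-j),\qquad0\leq j\leq e.
\]
By \eqref{eq:jet}, the bundle $\sJ^{\otimes q}$ has a resolution whose term in degree $-a$, for $0\leq a\leq q$, is a direct sum of copies of $(\sN^\vee)^{\otimes a}$. It follows that $Lf^*\sF$ is an iterated extension of $(q+1)(e+1)$ objects, one for each pair $(a,j)$. The object indexed by $(a,j)$ is a direct summand of a sum of copies of $\sB[s]$, where
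\[
s=a+j,\qquad\sB=h^*\bigl((\sN^\vee)^{\otimes s}(P-jH)\bigr).
\]
Since $s\leq q+e$, it is enough to show that $\sB[s]$ dies in $s+1$ steps.

If $s=0$, then $M_c\otimes\sB$ is an $r$-positive line bundle and there is nothing to prove. Assume $s\geq1$. The bundle $\sE=\bigwedge^{e-1}\sN$ is globally generated, and $\sE\otimes\det\sE=\sN^\vee(eR)$. As $F\sim h^*A$, we have
\[
\sB(F)=h^*\bigl((\sE\otimes\det\sE)^{\otimes s}((m-es)R+P-jH)\bigr).
\]
Here $m\geq es$ and $j\leq r$, so $M_c\otimes\sB(F)$ has no higher cohomology by Lemma \ref{L:pos}(i). The connecting map
\[
H^{i+s-1}(F,M_c\otimes\sB(F)|_F)\to H^{i+s}(Z,M_c\otimes\sB)
\]
is thus surjective for every $c$. Since $i+s-1>0$, it remains to show that
\begin{equation}\label{eq:onF}
M_{c+s+1}\otimes\sB(F)|_F\to M_c\otimes\sB(F)|_F
\end{equation}
induces zero on higher cohomology.

Let $\sA$ be the source of $\alpha$, and regard $u=\det\alpha$ as a section of a line bundle $\sL$ on $F$. The transpose of $\alpha$ and its adjugate give maps
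\begin{equation}\label{eq:adj}
(h^*\sN^\vee)^{\otimes s}|_F\to(\sA^\vee)^{\otimes s}\to(h^*\sN^\vee)^{\otimes s}|_F\otimes\sL^{s}
\end{equation}
whose composite is multiplication by $u^s$. Let $\tau$ be the canonical section of $\sO_Z(T)$. We claim that $\tau^{s+1}|_F=u^s\omega$ for some global section $\omega$ of $\sL^{-s}((s+1)T)$ on $F$.

To see this, work locally. Let $\varphi$ be an equation of $F$, and let $\tilde u$ be a lift of $u$ to $Z$. Then $(\varphi,\tilde u)=(\tau)$, so $\varphi=\tau\varphi'$ and $\tilde u=\tau u'$, where $\varphi'$ and $u'$ generate the unit ideal. The class of $u'$ modulo $\varphi'$ is invertible, and does not depend on the lift. Let $\beta$ be its inverse. Then $\omega=\tau\beta^s$ is well defined modulo $\varphi$, and $u^s\omega=\tau^{s+1}$ on $F$. If $\tau$ and $u$ are multiplied by units, $\omega$ changes as $\tau^{s+1}u^{-s}$ does. The local sections therefore glue, which proves the claim.

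Following \eqref{eq:adj} by multiplication by $\omega$, we find that \eqref{eq:onF} factors through
\[
M_{c+s+1}(F+h^*P-jH)|_F\otimes(\sA^\vee)^{\otimes s}.
\]
As $\sA^\vee=\sO_F^{\oplus(e-1)}\oplus\sO_F(1)$, this is a direct sum of sheaves $M'(F)|_F$, where $M'$ is a $0$-positive line bundle on $Z$. The divisor $F$ is nef, so neither $M'$ nor $M'(F)$ has higher cohomology. The same is then true of $M'(F)|_F$.
\end{proof}

The divisor $G$ supplies a chain of line bundles to which the lemma applies. Their successive quotients lie over smaller subvarieties of $\P^r$, and this permits an induction.

\begin{prop}\label{P:main}
With the notation of \eqref{eq:const}, we have $H^i(X,\sF(k))=0$ for all $i>0$ and all $k\geq r\nu b$.
\end{prop}

\begin{proof}
We prove the following statement by induction on $w$.
\begin{quote}
Let $Z$ be a smooth projective variety of dimension at most $r$, and let $f:Z\to\P^r$ have image of dimension $w$. If $M$ is $t$-positive with $t\geq r+w\nu b$, then $H^i(Z,M\otimes Lf^*\sF)=0$ for all $i>0$.
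\end{quote}
The proposition is the case $Z=\P^r$ and $M=\sO(k)$, since $\sO(k)$ is $(k+r)$-positive.

Apply Proposition \ref{P:div} to $W=f(Z)$. By Lemma \ref{L:pos}(iii) and the projection formula, we may replace $Z$ by a higher model. So we assume that $f$ factors through $Z_0$, and that $\Delta+G$ has simple normal crossing support. For $0\leq c\leq\nu$, put
\[
M_c=M-\lfloor\Delta+cG\rfloor.
\]
This family changes at finitely many rational values of $c$. After slightly increasing the coefficients of $\Delta$ along the components of $G$, we may assume that exactly one component of $G$ is subtracted at each such value. Note that $M_0=M$ and
\begin{equation}\label{eq:frac}
M_c-K_Z-\{\Delta+cG\}=M-K_Z-\Delta-cG .
\end{equation}

If $w=0$, then $G=0$ and $M_c=M$. If $w>0$, then \eqref{eq:frac} shows that $M_c$ is $(t-cb)$-positive. In either case $M_c$ is $r$-positive. Since $G\geq T$ and $T$ is integral, we have $M_c-M_{c+1}\geq T$. By Lemma \ref{L:kill}, the map
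\begin{equation}\label{eq:map}
H^i(Z,M_\nu\otimes Lf^*\sF)\to H^i(Z,M\otimes Lf^*\sF)
\end{equation}
is zero for $i>0$.

We finish by showing that \eqref{eq:map} is also surjective. This is clear if $G=0$. Otherwise, let $c$ be a value at which a component $S$ of $G$ is subtracted. For small $\epsilon>0$ there is an exact sequence
\[
0\to M_c\to M_{c-\epsilon}\to M_c(S)|_S\to0 .
\]
The smooth variety $S$ is not a component of $\{\Delta+cG\}$. By \eqref{eq:frac} and adjunction, $M_c(S)|_S$ is $(t-cb)$-positive, with divisor $\{\Delta+cG\}|_S$.

Moreover, $G$ is pulled back from $Z_0$, which is birational to $W$, so $\dim f(S)\leq w-1$. As $t-cb\geq r+(w-1)\nu b$, the inductive hypothesis gives
\[
H^i\bigl(S,M_c(S)|_S\otimes L(f|_S)^*\sF\bigr)=0\qquad\text{for }i>0.
\]
Thus $H^i(M_c\otimes Lf^*\sF)\to H^i(M_{c-\epsilon}\otimes Lf^*\sF)$ is surjective. The map \eqref{eq:map} is a composite of finitely many such maps.
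\end{proof}

\subsection{Proof of the Main Theorem}

The bound of Proposition \ref{P:main} has order $\sqrt{g+d}$. To remove the degree we use the classical fact that $d\leq4g+5$ except on scrolls (cf.\ \cite{Ha69}). Scrolls can be treated directly.

\begin{thm}\label{T:jet}
For all $n\geq1$ and $q\geq0$ there is a constant $C(n,q)$ such that $H^i(X,\sJ^{\otimes q}(kH+P))=0$ for all $i>0$, all nef divisors $P$, and all $k\geq C(n,q)\sqrt{g+1}$. If $q\leq n+1$, one may take $C(n,q)=40(n+1)^3(n+2)^3$.
\end{thm}

\begin{proof}
We count a curve as a scroll over itself.

\smallskip
\emph{Case (1): $(X,H)$ is not a scroll over a curve.} We first recall why $d\leq4g+5$. This is clear for projective space, for quadrics and for the Veronese surface. In all other cases $K_X+(n-1)H$ is nef (\cite[\S7.2]{BS}). A general surface section $S$ then satisfies
\[
0\leq(K_S+H)^2=K_S^2+4g-4-d.
\]
If $S$ is birationally ruled, then $K_S^2\leq9$ and the inequality follows. If it is not, then $K_S\cdot H\geq0$, so $d\leq2g-2$.

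Therefore $2g-2+2d\leq10(g+1)$, and Proposition \ref{P:main} gives the first assertion. If $q\leq n+1$, then in \eqref{eq:const} we have
\[
m\leq2(n+1)^2,\qquad\nu\leq2(n+2)^3,\qquad b\leq5r(n+1)\sqrt{g+1}.
\]
Since $r<2(n+1)$, it follows that $r\nu b\leq40(n+1)^3(n+2)^3\sqrt{g+1}$.

\smallskip
\emph{Case (2): $(X,H)$ is a scroll.} Let $\pi:X\to\Gamma$ be the bundle of rank one quotients of a vector bundle $\sE$ on a curve $\Gamma$ of genus $g$, with tautological class $H$. Write $\mu^-$ for the least slope of a quotient bundle, and put $\mu=\mu^-(\sE)$.

A quotient of $\sE$ of degree $d'$ defines a smooth subscroll of degree $d'$, whose general curve section is isomorphic to $\Gamma$. Hence $d'>\sqrt{2g}$, and so $\mu>\sqrt{2g}/n$. If $g=0$, then $\mu\geq1$.

We use three standard facts (\cite[Lemmas 1.12, 2.5 and 5.4]{Bu}).
\begin{itemize}
\item A vector bundle on $\Gamma$ with $\mu^->2g-2$ has no $H^1$.
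\item The invariant $\mu^-$ is additive on tensor products.
\item The nef divisor $P$ can be written as $lH+\pi^*D$, with $l\geq0$ and $l\mu+\deg D\geq0$.
\end{itemize}
By the exact sequence $0\to\pi^*\omega_\Gamma(1)\to\sJ\to\pi^*\sE\to0$, the bundle $\sJ^{\otimes q}(kH+P)$ has a filtration whose quotients have the form
\[
\pi^*\bigl(\omega_\Gamma^{\otimes a}\otimes\sE^{\otimes(q-a)}(D)\bigr)(k+l+a),\qquad0\leq a\leq q.
\]
For $k\geq0$ these have no higher direct images, and their direct images satisfy
\[
\mu^-\geq a(2g-2)+(k+q)\mu.
\]
This exceeds $2g-2$ when $g\geq1$ and $k\geq n\sqrt{2g}$, and also when $g=0$ and $k\geq q$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $k\geq40(n+2)^6\sqrt{g+1}$. For $q\leq n+1$ we have
\[
k-q\geq40(n+1)^3(n+2)^3\sqrt{g+1},
\]
and $\bigwedge^q\sJ$ is a direct summand of $\sJ^{\otimes q}$. Twist \eqref{eq:koszul} by $kH+P$. By Theorem \ref{T:jet}, we obtain a finite left resolution of $\Omega^p_X(kH+P)$ by sheaves with no higher cohomology. Hence $\Omega^p_X(kH+P)$ has none.
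\end{proof}

\subsection{Tensors, Generators and Residues}

The same order of growth holds for covariant tensors of every type, such as symmetric differentials.

\begin{cor}
There is a constant $C'(n,q)$ such that $(\Omega^1_X)^{\otimes q}(kH+P)$ has no higher cohomology when $P$ is nef and $k\geq C'(n,q)\sqrt{g+1}$.
\end{cor}

\begin{proof}
Take the $q$-th tensor power of the resolution \eqref{eq:koszul} of $\Omega^1_X$. Its terms are direct sums of summands of the bundles $\sJ^{\otimes a}(-a)$ with $a\leq q(n+1)$. Now apply Theorem \ref{T:jet}.
\end{proof}

Two familiar statements about sufficiently high multiples of $H$ also become effective.

\begin{cor}
Let $k_0=\lceil40(n+2)^6\sqrt{g+1}\,\rceil$.
\begin{enumerate}[\upshape (i)]
\item The ring $\bigoplus_{k\geq0}H^0(X,\sO_X(k))$ is generated in degrees at most $k_0+n$.
\item Let $Y\in|kH+P|$ be smooth, where $k\geq k_0$ and $P$ is nef. For $1\leq p\leq n$, the residue map
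\[
H^0(X,\omega_X(pY))\to F^{n-p}H^{n-1}(Y,\C)_{\mathrm{van}}
\]
to the Hodge filtration on the vanishing cohomology of $Y$ is surjective.
\end{enumerate}
\end{cor}

\begin{proof}
By the Main Theorem $\sO_X(k_0+n)$ is $0$-regular, so (i) follows from Mumford's theorem (\cite[Thm.~1.8.5]{Laz}). Statement (ii) is a theorem of Griffiths, valid for a smooth ample divisor $Y$ such that $H^i(X,\Omega^j_X(lY))=0$ for all $i,l>0$ and $j\geq0$ (\cite[Thm.~6.5]{Vo}). The Main Theorem supplies this hypothesis.
\end{proof}

\subsection{Examples and Sharpness}

Hypersurfaces show that the square root cannot be replaced by a function of slower growth.

\begin{ex}\label{E:hyp}
Let $X\subset\P^{n+1}$ be a smooth hypersurface of degree $d>n+2$, so that $g=\binom{d-1}{2}$. Put $k_p=(p+1)d-n-2$. Then $H^n(\sO_X(k_0))=H^n(\omega_X)\neq0$. For $1\leq p<n$, consider the exact sequence
\[
0\to\Omega^{p-1}_X(k_{p-1})\to\Omega^p_{\P^{n+1}}(k_p)|_X\to\Omega^p_X(k_p)\to0 .
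\]
Since $k_p>d$, the middle term has no higher cohomology, by Bott's theorem on $\P^{n+1}$. By induction,
\[
H^{n-p}(X,\Omega^p_X(k_p))\neq0\qquad\text{for }0\leq p<n.
\]
As $d\to\infty$ we have $k_p\sim(p+1)\sqrt{2g}$. So the order $\sqrt g$ is optimal for each $p<n$, and the constant in the Main Theorem cannot be taken smaller than $n\sqrt2$.
\end{ex}

It is essential that $H$ define an embedding.

\begin{ex}
Let $\pi:X\to\P^n$ be the double cover branched along a smooth hypersurface of degree $2g+2$. The pullback $H$ of a hyperplane is ample and base point free, with sectional genus $g$. Since $\pi_*\sO_X=\sO\oplus\sO(-g-1)$, we have $H^n(X,\sO_X((g-n)H))\neq0$. The threshold is thus at least linear in $g$.
\end{ex}

Finally, the Main Theorem applies in a range where $kH-K_X$ need not be nef.

\begin{ex}\label{E:roth}
Let $g\geq2$, and let $H$ and $F$ be the tautological class and the class of a fiber on the projectivization of $\sO^{\oplus2}\oplus\sO(g)$ over $\P^1$. A general $X\in|2H+F|$ is a smooth surface on which $H$ is very ample; it is a Roth surface in the sense of Ilic (\cite[Thm.~3.7]{Il}). By adjunction $K_X=-H+(g-1)F$, and the sectional genus is $g$. The surface meets the projectivization of $\sO^{\oplus2}$ in a curve $L$ with $H\cdot L=1$ and $F\cdot L=2$. Hence $(kH-K_X)\cdot L<0$ for all $k<2g-3$.
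\end{ex}

\end{document}
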